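# Branched coverings of spheres along submanifolds in dimensions five, six and seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed connected oriented smooth manifold of dimension 5, 6 or 7 is a branched covering of the sphere whose branch set is a smoothly embedded submanifold. This was known to be true in dimensions at most 4 and false in dimensions at least 8. In dimension 5 the covering can be chosen to be simple. In loose analogy with a strategy of Klug and Miller for building concordances, we first separate the sheets of the branch set, at the cost of changing the covering manifold, and then recover the manifold by ambient surgery.

## 1. Introduction

The aim of this paper is to determine the dimensions in which Alexander's branched covering theorem holds with a nonsingular branch set. Alexander [Ale20] showed that every closed oriented PL $n$-manifold is a covering of $S^n$ branched over a subcomplex. The subcomplex can be taken to be a submanifold if $n\le4$, and in general it cannot if $n\ge 8$. We settle the three remaining dimensions.

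We work in the smooth category. The letter $M$ always denotes a closed connected oriented $n$-manifold. Submanifolds need not be connected or orientable.

In §2 we describe earlier work and a related construction. In §3 we define formal coverings, and in §4 we turn them into branched coverings. In §5 we construct formal coverings in dimensions 5, 6 and 7. Examples in §6 show that the main theorem is sharp, and §7 lists two questions.

**Definition 1.1.** The map $z\mapsto z^e$ of $\mathbb C$ is equivariant for a homomorphism $O(2)\to O(2)$. So a plane bundle $\nu$ determines a plane bundle $\nu^{(e)}$ and a *power map* of disk bundles $D(\nu)\to D(\nu^{(e)})$, of *index* $e$.

**Definition 1.2.** A map $f:M\to S^n$ is a *smooth branched covering* if there is a closed embedded codimension-two submanifold $B\subset S^n$ such that:

- $f$ is a covering over $S^n-B$;
- on each component of the preimage of a tubular neighborhood of $B$, the map $f$ is a power map followed by a covering of disk bundles.

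The components of $f^{-1}(B)$ of index at least 2 form the *ramification locus*. We call $f$ *elementary* if it is injective on this locus, and *simple* if moreover the locus has index 2 everywhere.

Our main result is the following.

**Theorem 1.3.** *If $5\le n\le7$, then every closed connected oriented $n$-manifold admits a smooth branched covering onto $S^n$. The covering can be chosen elementary with indices at most 3, and simple when $n=5$.*

The proof uses a criterion that holds in all high dimensions. A formal covering (Definition 3.1) consists of a branched covering near a proposed ramification locus, and only a stable framing elsewhere.

**Theorem 1.4.** *Let $n\ge5$. Then $M$ admits an elementary smooth branched covering onto $S^n$ if and only if it admits a formal covering. The only indices needed are 2 and those of the formal covering.*

## 2. Low-dimensional motivation

This section is not needed for the proofs. Every closed oriented 3-manifold is a simple covering of $S^3$ branched over a knot, by Hilden, Hirsch and Montesinos (see [IP02] for the history). In dimension 4, Piergallini obtained an immersed branch surface, and the double points were later removed.

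**Theorem 2.1** (Iori–Piergallini [IP02]). *Every closed connected oriented PL 4-manifold is a simple 5-fold covering of $S^4$ branched over a locally flat surface.*

Berstein and Edmonds [BE78] gave counterexamples in dimensions $n\ge8$. Characteristic classes, classifying spaces and cobordism classes of branched coverings were then studied by Brand [Bra79, Bra80], Hilden and Little [HL80], Stong [Sto83] and Nagy [Nag17]. Recently, Aranda, Blackwell, Kim, Naylor and Pongtanapaisan [ABKNP26] described the multisections of 5-manifolds that cover $S^5$ with an embedded branch set. By Theorem 1.3, every closed connected oriented 5-manifold is of this kind.

Our use of ambient surgery follows Klug and Miller [KM19], who build on Sunukjian [Sun15]. To embed a concordance in a 5-manifold, they lift it to a covering space and make the lifts disjoint, allowing their topology to change. This step has a mod 2 obstruction, coming from double circles preserved by an involution. They then restore the topology by ambient surgery along disks, whose translates are disjoint by general position.

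Our proof has two loosely analogous steps, with the sheets of a branched covering in place of the lifts. Disjointness is achieved up to bordism in §4.2 and §5.2. The manifold is restored in §§4.3–4.4 and §5.3. Klug and Miller control the fundamental group of the complement with a dual sphere. There are no dual spheres in $S^n$, and we use a large number of sheets instead.

## 3. Formal coverings

Let $R\subset M$ be a closed codimension-two submanifold with an index $e\ge2$ on each component. Let $\nu$ be its normal bundle, $N=D(\nu)$ a tubular neighborhood, and $X=M-\mathring N$.

The fiberwise derivative of the power map trivializes $\nu-\nu^{(e)}$ over $\partial N$. Extending by zero gives a stable bundle $\xi(R)$ on $M$, which goes back to Brand [Bra79]. Over $N$, the difference $TM-\xi(R)$ is $TR\oplus\nu^{(e)}$, the tangent bundle of $D(\nu^{(e)})$.

**Definition 3.1.** A *tangential covering* of $M$ is such an $R$ together with a stable trivialization $\theta$ of $TM-\xi(R)$. It is a *formal covering* if $\theta|_N$ is induced, up to homotopy, by an embedding $D(\nu^{(e)})\hookrightarrow S^n$ and the standard stable framing of $S^n$.

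The derivative of a smooth branched covering defines a tangential covering. This is formal when the covering is elementary, which proves one direction of Theorem 1.4. By connected sum with the double branched covering $S^n\to S^n$, we can always assume that $R$ has a component of index 2.

**Lemma 3.2.** *Let $U$ be the mod 2 Thom class of the components of even index.*

1. *$w_{i+2}(\xi(R))=Uw_1(\nu)^i$ for $i\ge0$.*
2. *If all indices are 2, then $p_1(\xi(R))\equiv0\pmod 3$.*
3. *If $\Sigma\subset S^4$ has index $e$ and normal Euler number $\epsilon$, then $\xi(\Sigma)$ is $\pm(e^2-1)\epsilon/2$ times a generator of $\pi_4BSO$.*

*Proof.* Let $\gamma$ be the universal plane bundle. The reduced cohomology of $MO(2)$ injects into that of $BO(2)$, both mod 2 and after inverting 2. So we may compute with $\gamma-\gamma^{(e)}$. On $BO(1)^2$, the bundle $\gamma^{(e)}$ is $\gamma$ for odd $e$ and $1\oplus\det\gamma$ for even $e$, which gives (1). After inverting 2, we have $p_1(\gamma-\gamma^{(e)})=(1-e^2)p_1(\gamma)$, and $p_1(\gamma)$ is the square of the twisted Thom class. This gives (2). It also gives (3), since a generator of $\pi_4BSO$ has $p_1=\pm2$. ∎

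**Move 3.3** (Insert a surface). Given $F^{n-4}\times D^4\subset \mathring X$ with $F$ closed, add $F\times\Sigma$ to $R$, where $\Sigma\subset D^4$ is a closed surface. We use two surfaces, each with normal Euler number $\pm2$:

- $\Sigma_2=\mathbb RP^2$, with index 2;
- $\Sigma_3=\#^3\mathbb RP^2$, with index 3.

They change $\xi(R)$ by $\pm3$ and $\pm8$ times, respectively, the pullback of a generator under the collapse map $M\to S^4$.

**Lemma 3.4.** *Let $n\le 7$. In any tangential covering, a part $F\times\Sigma_3$ inserted in this way satisfies the embedding condition of Definition 3.1, inside any given ball of $S^n$.*

*Proof.* Over $F\times D^4\simeq F$, the trivialization $\theta$ is the product of a stable framing of $F$ and a trivialization over $D^4$. Since $2(n-4)<n$, immersion theory and general position embed $F\times D^4$ in the ball with any prescribed stable framing.

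The surface $\#^3\mathbb RP^2$ also embeds in $D^4$ with normal Euler number $\pm6$, and this embeds $D(\nu^{(3)})$. Its framing differs from the required one by a class in $H^1(\Sigma_3;\mathbb Z/2)$. This class lifts to $H^1(\Sigma_3;\mathbb Z^w)$, since $H^2(\Sigma_3;\mathbb Z^w)=\mathbb Z$. So a rotation of the fibers corrects it. ∎

## 4. From formal coverings to branched coverings

We now prove Theorem 1.4. Fix a formal covering with a component of index 2, and put $k=\lfloor n/2\rfloor$ and $\pi=\pi_1M$. Let $N_0\subset S^n$ be the embedded disk bundle, $B_0$ its zero section and $E_0$ its exterior. Let $f_0:N\to N_0$ be the power map. We may assume that $\theta$ is induced by $f_0$ along $\partial N$.

### 4.1. Configuration spaces

Let $Q=\Omega^\infty\Sigma^\infty X_+$, with components $Q_j$ for $j\in\mathbb Z$. Let $C_j\simeq(X^j)_{hS_j}$ be the space of $j$ unordered disjoint little cubes in $I^\infty$, each labeled by a point of $X$. It classifies $j$-fold coverings whose total space is mapped to $X$. The collapse maps $\sigma:C_j\to Q_j$ commute with juxtaposition, which we write as $+$. Let $\Phi_j$ be the homotopy fiber of $\sigma$.

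A space has *type $F_m$* if it is equivalent to a complex with finite $m$-skeleton. This property passes to finite covers, and from the base and fiber of a fibration to the total space. Fix $m=n+2$.

**Lemma 4.1.** *For large $j$, the space $\Phi_j$ has type $F_m$, and $\tilde H_i(\Phi_j)=0$ for $i\le m$. The group $\pi_1\Phi_j$ maps onto the commutator subgroup of $\pi_1C_j=\pi_1X\wr S_j$, with abelian kernel.*

*Proof.* By the Barratt–Priddy–Quillen–Segal theorem, in the form given by [Seg73, RW13], the map $\operatorname{hocolim}C_j\to Q_0$ is a homology isomorphism for all local coefficients on $Q_0$. These coefficient systems are abelian. With abelian coefficients, $H_i(C_j)\to H_i(C_{j+1})$ is an isomorphism for $i\le(j-2)/3$ [Kra19, Theorem D].

So for large $j$, the map from the maximal abelian cover $C_j'$ to the universal cover $Q_j'$ is a homology isomorphism through degree $m+2$. The Serre spectral sequence and the homotopy sequence now give everything except finiteness.

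Consider the fibration $\Omega Q_j'\to\Phi_j\to C_j'$. The homotopy groups of $Q_j'$ are finitely generated, so it suffices to show that $C_j'$ has type $F_m$. Let $X\to T^r$ classify $H_1(X)$ modulo torsion. Then $C_j'$ is a finite cover of a space that fibers over $BS_j$, with fiber the homotopy fiber of the sum map $X^j\to T^r$. It remains to prove the following claim, a variant of the finiteness properties of Stallings–Bieri groups.

*If $Z$ is connected of type $F_m$ and $Z\to T^r$ is onto on $\pi_1$, then the fiber of $Z^j\to T^r$ has type $F_m$ for all large $j$.*

One value of $j$ suffices, because the fiber for $j+1$ fibers over $Z$ with fiber the one for $j$. If $r=1$, replace $Z$ by a closed manifold with an $m$-connected map to $Z$. Represent the map to $S^1$ by a Morse function without local extrema. The sum function on $Z^j$ has all indices and coindices at least $j$. So the infinite cyclic cover is built from a compact level set by attaching cells of dimension at least $j$.

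If $r>1$, choose $a$ by induction so that the fiber $Z_1$ of $Z^a\to T^{r-1}$ has type $F_m$. The fiber of $Z^{ab}\to T^r$ fibers over a torus, with fiber that of $Z_1^b\to S^1$. Now apply the case $r=1$. ∎

**Lemma 4.2.** *Let $j$ be large. Suppose that $\pi_1\Phi_j\to\pi_1C_j$ factors through a group $\Gamma$, and that its image $K$ in $\Gamma$ is normal. If $t\in\Gamma$ maps to a transposition in $S_j$, then $K\subset\langle\langle t\rangle\rangle$.*

*Proof.* Write the commutator subgroup of $\pi_1C_j$ as $\Lambda\rtimes \mathrm{Alt}_j$. The group $\Lambda$ is generated by elements supported in two coordinates. The subgroup $K_0=K\cap\langle\langle t\rangle\rangle$ contains $[K,t]$, so it maps onto $\mathrm{Alt}_j$. Conjugation by its image can therefore move the support of any generator of $\Lambda$ off the support of any other. Hence $\Lambda\rtimes \mathrm{Alt}_j$ is abelian modulo the image of $K_0$. So $K/K_0$ is solvable. It is also perfect, and thus trivial. ∎

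### 4.2. A covering with the wrong total space

Extend $f_0$ to a map $g:M\to S^n$ of large degree $d$. After transversality and shrinking of $N_0$, we have $g^{-1}(N_0)=N\sqcup N'$, where $N'\to N_0$ is a map of disk bundles.

The Pontryagin–Thom construction identifies maps from a manifold $V$ to $Q$ with manifolds over $V$ that are stably framed relative to $V$ and mapped to $X$. Apply it to the zero section of $N'$ and to $g^{-1}(E_0)$, both framed by $\theta$. We obtain maps $c_B:B_0\to Q$ and $c_E:E_0\to Q_d$ with

$$c_E|_{\partial N_0}=\sigma\tau+c_B\,p.\tag{1}$$

Here $p:\partial N_0\to B_0$ is the projection, and $\tau:\partial N_0\to\coprod C_e$ classifies the covering $\partial N\to\partial N_0$.

Let $E_P$ be the homotopy pullback of $\sigma:C_d\to Q_d$ along $c_E$. Over a component of $B_0$ of index $e$, let $B_P$ be the homotopy pullback of $C_{d-e}\to Q_{d-e}$ along $c_B$. Let $N_P$ be the pullback of the disk bundle $N_0$ to $B_P$. By (1), adding $\tau$ defines a map from its circle bundle to $E_P$. Glue along the mapping cylinder, which we regard as part of $E_P$, to obtain

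$$q:P=E_P\cup N_P\to S^n.$$

The space $P$ carries a $d$-fold branched covering $\tilde P$. Over $E_P$ it is the covering $\tilde E_P$ classified by $C_d$. Over $N_P$ it is the pullback of $f_0$, together with the covering classified by $C_{d-e}$. The labels and the inclusion of $N$ define a map $h:\tilde P\to M$ with $h(\tilde E_P)\subset X$.

**Proposition 4.3.** *The map $q$ has an $n$-connected homotopy section $s$, and $h$ is $n$-connected. Make $s$ transverse to $B_P$ by any homotopy, and let $f:M'\to S^n$ be the pullback of $\tilde P$. Then $h:M'\to M$ is a normal map, normally bordant to the identity.*

*Proof.* Over each of $E_0$, $N_0$ and $\partial N_0$, the homotopy fiber of $q$ is some $\Phi_j$. So $q$ is a homology isomorphism through degree $m$. By van Kampen's theorem, $\pi_1P$ is normally generated by the image of $\pi_1\Phi_d$. This image is trivial by Lemma 4.2, applied to $\pi_1E_P$ and a meridian of index 2. The statement about $s$ follows.

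The tautological covering of $C_d$ is equivalent to $X\times C_{d-1}$. So $\tilde E_P\to E_0\times X$ has homotopy fiber $\Phi_{d-1}$. Likewise, the unramified part over $N_P$ maps to $N_0\times X$ with fiber $\Phi_{d-e-1}$, and the ramified part maps to $N$ with fiber $\Phi_{d-e}$. These maps combine to give

$$\tilde P\to(S^n\times X)\cup_{\partial N}N,$$

which is a homology isomorphism with all local coefficients through degree $m$. Its kernel on $\pi_1$ is normally generated by

$$K=\operatorname{im}(\pi_1\Phi_{d-1}\to\pi_1\tilde E_P).$$

By Lemma 4.2, applied to an unramified lift of a meridian of index 2, the group $K$ dies in $\pi_1\tilde P$. The target maps $n$-connectedly to $M$, so $h$ is $n$-connected.

Finally, take a homotopy $H:S^n\times I\to S^n$ from $qs$ to the identity, transverse to $B_0$. Pull back $c_B$, $c_E$ and $f_0$ along $H$. At the end $qs$, the paths in the homotopy pullbacks deform the first two maps to those of the actual coverings, preserving (1). The Pontryagin–Thom construction then gives a bordism $W$ from $M'$ to $M$, with a map $h:W\to M$. Its ramified part $R_W$ is pulled back from $R$, and the framings give $TW\cong\xi(R_W)=h^*\xi(R)\cong h^*TM$ stably. ∎

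Write $B$ for the branch set of $f$, $E$ for its exterior, and $\tilde E=f^{-1}(E)$. Over $\tilde E$, the normal map identifies $\theta$ with the pullback of the framing of $S^n$.

### 4.3. Ambient surgery on the branch set

The next move is the ambient surgery of [Sun15, KM19], carried out compatibly with $s$. Proposition 4.5 is in the spirit of Quinn's almost canonical inverse images [Qui74].

**Move 4.4** (Ambient surgery). Let $0\le j\le k-1$ and $\beta:(D^j,\partial)\to(B_P,B)$. Trivialize the disk bundle over $\beta$, and push $\beta$ into $E_P$ along the first vector. Suppose we are given a homotopy in $E_P$, rel boundary, from this pushoff to a disk $\Delta$ in $E$.

By general position, $\Delta$ is embedded with its boundary on $B$. The second vector extends to a normal field on $\Delta$, since $j-1<n-j-1$. Its orthogonal complement frames $\partial\Delta$ in $B$.

Attach the handle $(D^j\times D^{n-1-j})\times D^2$ to $S^n\times I$ with this framing, and map it to $N_P$ over $\beta$. Cancel it by a $(j+1)$-handle in the exterior, attached along the union of $\Delta$ and the pushed-off core, and mapped by the given homotopy. The result is a homotopy of $s$.

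Its effect is to replace $B$ and $E$ by

$$B\cup D^j\qquad\text{and}\qquad E\cup(D^j\times S^1)\cup D^{j+1}.$$

More precisely, the new branch set and the new exterior map to these spaces by maps that are $(k-1)$-connected and $k$-connected, respectively. Up to homotopy, the second space is $E$ with one $(j+1)$-cell attached. Finitely many such moves can be made at once.

**Proposition 4.5.** *After a homotopy of $s$, the map $B\to B_P$ is $(k-1)$-connected and the map $E\to E_P$ is $k$-connected.*

*Proof.* Suppose the two maps are $(j-1)$-connected and $j$-connected, where $0\le j\le k-1$. We raise both numbers by one. The spaces $B_P$ and $E_P$ have type $F_m$, so finitely many $j$-cells $\beta$ make the first map $j$-connected. The disks $\Delta$ exist because the second map is $j$-connected. Perform Move 4.4 on these cells.

If $j=0$, the finitely generated group $\pi_1E_P$ is generated by meridians, because $\pi_1P=1$. Move 4.4 realizes any meridian on a new small sphere, so we can make $\pi_1E\to\pi_1E_P$ onto.

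If $j\ge1$, let $\Pi=\pi_{j+1}(E_P,E)$, written additively even when $j=1$. The Thom isomorphism gives an exact sequence

$$H_j(B_P,B;\mathbb Z^w)\to H_{j+1}(E_P,E)\to H_{j+1}(P,S^n),$$

whose outer terms vanish. By the relative Hurewicz theorem, $\Pi$ is generated by elements $x-gx$ with $g\in\pi_1E$. Since meridians generate $\pi_1E$, finitely many elements $x-tx$, with $t$ a meridian, generate $\Pi$ under the action of $\pi_1E$.

For each of these, move the basepoint so that $t$ is a circle fiber. Perform Move 4.4 with $\beta$ constant, with $\Delta=\partial x$, and with $x$ as the homotopy. The pushed-off core, with its constant nullhomotopy, represents a class fixed by $t$. The canceling handle identifies this class with $x$. So $x-tx$ is killed. ∎

**Corollary 4.6.** *The map $h:M'\to M$ is now $k$-connected, and $\pi_{k+1}(\tilde E_P,\tilde E)\to\pi_{k+1}(M,M')$ is onto.*

*Proof.* The space $\tilde E_P$ is built from $\tilde E$ with cells of dimension at least $k+1$. The space $\tilde P$ is built from $M'\cup\tilde E_P$ with cells of dimension at least $k+2$. So the $(k+1)$-cells of $\tilde E_P$ generate $\pi_{k+1}(\tilde P,M')\cong\pi_{k+1}(M,M')$ over $\mathbb Z\pi$. Finally, $\pi_1\tilde E\to\pi$ is onto. ∎

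Each element of $\pi_{k+1}(M,M')$ determines a regular homotopy class of immersions $S^k\times D^{n-k}\to M'$ [Wal99, Theorem 1.1]. By Corollary 4.6 we can take the immersion in $\tilde E$ and its nullhomotopy in the framed manifold $X$. Then the framing pulled back from $S^n$ extends over $D^{k+1}\times D^{n-k}$. Immersion theory now gives:

$(*)$ The composite of this immersion with $f$ is regularly homotopic to a standard embedding $S^k\times D^{n-k}\subset S^n$.

### 4.4. Restoring the manifold

**Move 4.7** (Add a sheet). Let $Z$ be a closed $k$-manifold and $l=n-k$. Suppose that $f$ is injective on $Z\times D^l\subset\tilde E$. Add a trivial sheet $S^n$ to $M'$, and remove the copies of $Z\times D^l$ from $M'$ and from this sheet. Glue in the product of $Z$ with the double covering $S^{l-1}\times I\to D^l$ branched over an unknotted $S^{l-2}$.

The result is an elementary smooth branched covering. Its new branch set is $Z\times S^{l-2}$, of index 2. Its total space is the upper boundary of $M'\times I\cup_{Z\times D^l}D^{n+1}$, where the gluing is by $f$ and a reflection of $D^l$. If $Z=S^k$ and the framed sphere is standard in $S^n$, this is surgery on $Z$.

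*Proof of Theorem 1.4 when $n=2k+1$.* Do surgery on the interior of $W$ to make $W\to M$ $(k+1)$-connected. Then $(W,M')$ and $(W,M)$ are $k$-connected, so $\pi_{k+1}(W,M')$ is stably free over $\mathbb Z\pi$ [Wal99, Lemma 2.3]. After connected sums of $W$ with $S^{k+1}\times S^{k+1}$, it has a basis with zero Whitehead torsion.

By Corollary 4.6, this basis is represented by immersed disks with boundary in $\tilde E$, whose images in $M$ can be deformed into $X$ rel boundary. Pipe their double points off to the boundary, as in [Wal99, Chapter 4]. This changes the boundaries by finger moves along arcs, and we choose these arcs in $\tilde E$.

The disks are now the cores of disjoint handles, whose complement in $W$ is an $s$-cobordism. So $M$ is obtained from $M'$ by surgery on a framed link in $\tilde E$ whose components satisfy $(*)$. By general position, $f$ is injective on this link.

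Let $L$ be a component. By $(*)$, the framed sphere $f(L)$ becomes standard in $S^n$ after finitely many crossing changes. Each is a finger move along an arc from $f(L)$ to itself. Since $S^n-f(L)$ is simply connected and $n\ge5$, we may isotope the arc into any homotopy class of paths in $E$, away from the other components. Choose a class whose lift starting on $L$ ends in a different sheet from $L$. Then the finger move lifts to an isotopy of the link in $\tilde E$.

So we may assume that each component is standard in $S^n$. Applying Move 4.7 to each of them produces $M$. ∎

When $n=2k$, spheres in different sheets can meet in $S^n$. We need one more move.

**Move 4.8** (Stabilize). Let $n=2k\ge6$, and let $t$ be a meridian of a component of $B$ of index $e$. In a small ball at the foot of $t$, take the connected sum of $B$ with the standard $S^{k-1}\times S^{k-1}\subset\mathbb R^{n-1}$. This is the trivial case of Move 4.4 with $j=k-1$. It preserves $\pi_1E$ and the conclusion of Proposition 4.5.

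The two factors bound $k$-disks on opposite sides of this hypersurface of $\mathbb R^{n-1}$. Enlarge these disks slightly to $D_1$ and $D_2$, and put

$$a=\partial(D_1\times[-1,1]),\qquad b=\partial(D_2\times[-2,2]).$$

These are embedded framed spheres in the exterior, meeting in two points. With suitable whiskers, their intersection number in $\mathbb Z[\pi_1E]$ is $\lambda(a,b)=1-t$.

Push the handlebody on the side of $D_1$ into $D^{n+1}$. The $e$-fold cyclic branched cover of $D^{n+1}$ along it is $\natural^{e-1}(S^k\times D^{k+1})$, and $M'$ changes by connected sum with the boundary of this cover. The lifts of $a$ die in the cover, because $a$ misses the handlebody. Since $\lambda(a,b)=1-t$, any $e-1$ lifts of $a$ and any $e-1$ lifts of $b$ together form a basis for $H_k$ of the boundary. So any $e-1$ lifts of $b$ form a basis for $H_k$ of the cover. The lifts of $a$ and $b$ to the unramified sheets lie in balls.

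*Proof of Theorem 1.4 when $n=2k$.* By Kreck [Kre99, Theorem 2], normally bordant $2k$-manifolds with $k$-connected normal maps become diffeomorphic after connected sums with $S^k\times S^k$, compatibly with their normal maps. Using Move 4.8 with $e=2$, we may therefore assume that $M'$ is the upper boundary of

$$W_1=M\times I\ \natural\ r(S^k\times D^{k+1}).$$

By Corollary 4.6, the spheres $S^k\times\mathrm{pt}$ are regularly homotopic to framed immersions $x_i$ in $\tilde E$ that satisfy $(*)$. We regard the $x_i$ as whiskered spheres in $E$.

Put $G=\pi_1E=\pi_1E_P$, $G_1=\pi_1\tilde E$ and $J=\ker(G_1\to\pi)$. The group $K\subset J$ from Proposition 4.3 is finitely generated, perfect and normal in $G_1$. The group $G$ acts on $J\backslash G=\{1,\dots,d\}\times\pi$. By Lemma 4.1, $K$ is transitive on $\{2,\dots,d\}\times\pi$. Hence $J\backslash G/J=\pi\sqcup\{*\}$.

For a subgroup $L\subset G$, call the family *$L$-disjoint* if the intersection numbers $\lambda(x_i,x_j)$, $i\ne j$, vanish in $\mathbb Z[L\backslash G/L]$, and the self-intersection numbers $\mu(x_i)$ vanish in the quotient of this group by $g\sim(-1)^kg^{-1}$.

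Our family is $J$-disjoint. The coefficients at elements of $\pi$ vanish because the spheres are regularly homotopic in $M'$ to disjoint embeddings. The sum of all coefficients vanishes because $H_k(S^n)=0$, and by $(*)$. So the coefficient at $*$ vanishes too.

*Step 1: making the family $K$-disjoint.* The group $J$ is generated by lifted meridians $t'$. Each is either a meridian $t\in G_1$, or a power $t^e$ of a meridian $t\notin G_1$. By the symmetry of $\lambda$, it suffices to show how to change one $\lambda(x_i,x_j)$, or one $\mu(x_i)$, by $\pm(1-t')g$.

Perform Move 4.8 at $t$. Let $u=1$ in the first case and $u=1+t+\dots+t^{e-1}$ in the second, so that $u(1-t)=1-t'$. Add $ua$ to $x_i$ and $\pm g^{-1}b$ to $x_j$, taking $j=i$ for $\mu$. This makes the required change.

We also enlarge $W_1$ by the new handles, and enlarge the family as follows. Choose $e-1$ of the sheets ramified at $t$, avoiding the base sheet. For each of them, let $g_1^{-1}b$ be the lift of $b$ to that sheet. Choose $\kappa\in K$ so that $(\kappa g_1)^{-1}b$ lies in an unramified sheet. Add the sphere $y=g_1^{-1}b-(\kappa g_1)^{-1}b$ to the family. Its only intersection number is

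$$\lambda(ua,y)=(1-t')(g_1-\kappa g_1),$$

which vanishes in $\mathbb Z[K\backslash G]$ because $t'$ normalizes $K$. By Move 4.8, the enlarged family is a basis of $H_k(W_1,M;\mathbb Z\pi)$. It differs from a handle basis by a triangular matrix with diagonal entries in $\pm\pi$.

*Step 2: embedding the family.* Write each generator of $K$ as a product of commutators of words in the generators. The resulting presentation defines a finite acyclic 2-complex mapping to $E$, with image $K$ on $\pi_1$. Since $k\ge3$, we can embed disjoint framed $(k+1)$-dimensional thickenings of this complex in $E$, one for each $x_i$, missing the spheres. The boundary of each is a homology sphere whose fundamental group maps onto $K$. Let $Z_i$ be its connected sum with $x_i$.

Since $\pi_1Z_i$ has image $K$ and the family is $K$-disjoint, the double points of the $Z_i$ can be paired by Whitney circles that are nullhomotopic in $E$. The Whitney trick makes the $Z_i$ disjoint and embedded in $E$, with trivial normal bundles. Their lifts to $\tilde E$ represent the same classes as the $x_i$ with $\mathbb Z\pi$ coefficients.

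Apply Move 4.7 to each $Z_i$. The new total space $M''$ is the upper boundary of $W_1$ with a ball attached along each $Z_i\times D^k$. Since $\pi_1Z_i$ dies in $\pi$ and $k\ge3$, both this cobordism and $M''$ have fundamental group $\pi$. Since $Z_i$ is a homology sphere, each ball contributes to the $\mathbb Z\pi$ chain complex as a single $(k+1)$-cell with boundary $[x_i]$, up to simple equivalence. So we have an $s$-cobordism, and $M''\cong M$. ∎

## 5. Formal coverings in dimensions five, six and seven

From now on, $5\le n\le7$. All tangential coverings will have the form $R=R_2\sqcup R_3$. Here $R_2\ne\emptyset$ has index 2, and $R_3=F\times\Sigma_3$ is inserted by Move 3.3 away from $R_2$. When $n=5$ we require $R_3=\emptyset$. We write $\nu$ for the normal bundle of $R_2$, and put $\zeta=\nu^{(2)}$.

**Definition 5.1.** Such a tangential covering is *good* if $D(\zeta)$ embeds in $S^n$ inducing $\theta$, in such a way that the double covering $S(\nu)\to S(\zeta)$ extends over the exterior.

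A good covering is formal, by Lemma 3.4. So it remains to find a good covering of $M$.

### 5.1. Tangential coverings

**Proposition 5.2.** *$M$ has a tangential covering of the above form.*

*Proof.* Let $\phi:MO(2)\to BSO$ classify $\gamma-\gamma^{(2)}$. We compute the homotopy groups of its fiber through degree 6.

By Lemma 3.2, $\phi$ is onto on mod 2 cohomology. Counting dimensions, its kernel in degrees at most 7 is spanned by

$$\omega=w_2w_4+w_3^2\qquad\text{and}\qquad Sq^1\omega=w_2w_5+w_3w_4.$$

Moreover, $Sq^2\omega=w_2w_6+w_3w_5$ is not a multiple of $w_2\omega$. By the relative Serre spectral sequence, the fiber has a map to $K(\mathbb Z/2,5)$ that is bijective on mod 2 cohomology through degree 6 and injective in degree 7. This map is therefore 7-connected at the prime 2.

After inverting 2, both spaces agree with $K(\mathbb Z,4)$ through degree 6, and $\phi$ multiplies $p_1$ by $-3$. So the only homotopy groups of the fiber through degree 6 are $\pi_3=\mathbb Z/3$ and $\pi_5=\mathbb Z/2$. Thus an oriented stable bundle over $M$ lifts to $MO(2)$ if its classes $p_1\bmod3$ and $\omega$ vanish.

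The Wu class $v_4=w_4+w_2^2$ of $M$ vanishes, since $n\le7$. For $x\in H^{n-6}(M;\mathbb Z/2)$ we have $w_2^3x=Sq^2(w_2^2x)=w_3^2x$. Hence $\omega(M)=0$.

If $n=5$, Wu's formula gives $p_1x=\mathcal P^1x=0$ for all $x\in H^1(M;\mathbb Z/3)$. So $p_1\equiv0\pmod3$, and we take $F=\emptyset$. If $n=6$ or $7$, the cokernel of $[M,S^4]\to H^4(M;\mathbb Z)$ is killed by 4, because $\pi_1^s=\pi_2^s=\mathbb Z/2$. So we can choose a framed $F$ with $p_1(TM-\xi(R_3))\equiv0\pmod3$. Subtracting $\xi(R_3)$ does not change the Stiefel–Whitney classes.

Lift $TM-\xi(R_3)$ to $MO(2)$. The lift is nullhomotopic on $F$, since $w_2(M)|_F=w_2(F)=0$ and $\pi_3MO(2)=0$. Transversality now gives $R_2$, disjoint from $F\times D^4$. If $R_2$ is empty, add a trivial sphere. ∎

### 5.2. Embedding the ramification locus up to bordism

Write $\mathbb P=\mathbb RP^\infty$. Let $\eta\in\pi_1^s$ and $\nu_{\mathbb H}\in\pi_3^s$ be the Hopf maps. By [Liu63],

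$$\pi_i^s(\mathbb P)=\mathbb Z/2,\ \mathbb Z/2,\ \mathbb Z/8,\ \mathbb Z/2,\ 0,\ \mathbb Z/2\qquad(i=1,\dots,6).$$

Multiplication by $\eta$ is injective on the first two groups. A generator of the third has nonzero mod 2 Hurewicz image. The fourth is generated by $\nu_{\mathbb H}$ on the bottom cell. That element is detected by $Sq^4$ on the bottom class of its mapping cone, so it is not a multiple of $\eta$.

Let $Y$ be the homotopy fiber of

$$w_2(\gamma)+w_2(M):BO(2)\times M\to K(\mathbb Z/2,2).$$

It classifies a plane bundle $\nu$, a map to $M$, and a spin structure on $\nu-\nu^{(2)}-TM$. We have $\pi_1Y=\mathbb Z/2\times\pi$. Let $T$ be the Thom space of $\zeta=\nu^{(2)}$ over $Y$, with mod 2 Thom class $U$. We abbreviate $w_i(\nu)$ to $w_i$. Then $Sq^1U=w_1U$ and $U^2=0$.

The trivialization $\theta$ lifts $R_2$ to $Y$ and frames $TR_2\oplus\zeta$. This defines a bordism class $\alpha\in\pi_n^s(T)$.

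The double covering $S(\nu)\to S(\zeta)$ is classified by a map to $\mathbb P$. As in the classifying spaces of [Bra80, HL80], put

$$A=\mathbb P\cup_{S(\zeta)}D(\zeta).$$

There is a cofibration $A\to T\to\Sigma\mathbb P$. By transversality, a class in the image of $\pi_n(A)$ is represented by a submanifold of $S^n$ as in Definition 5.1.

Let $u$ generate $H^1(\mathbb P;\mathbb Z/2)$. On $S(\zeta)$, which is the projective bundle of $\nu$, we have $u^2=w_1u+w_2$. The sum of a trivial line and the tautological line defines a map $\mathbb P\to Y$, and hence a map $\Sigma\mathbb P\to T$. The relation shows that the composite $\Sigma\mathbb P\to T\to\Sigma\mathbb P$ is an equivalence. Also $A$ is simply connected, by van Kampen's theorem. So $T\simeq A\vee\Sigma\mathbb P$.

The Thom isomorphism now shows that $A$ is 2-connected, with

$$\pi_3A=V:=H_1(M;\mathbb Z/2).$$

The classes $Ux$, for $x\in H^1(M;\mathbb Z/2)$, make up $H^3(A;\mathbb Z/2)$. The same construction with $BO(2)$ in place of $Y$ gives $T_0\simeq A_0\vee\Sigma\mathbb P$, where $A_0$ is 3-connected.

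Call a stable class *unstable* if it is represented by a map of spaces. Let $D_2A$ be the extended square of $A$. Since $A$ is 2-connected and $n\le7$, the metastable sequence

$$\pi_n(A)\to\pi_n^s(A)\xrightarrow{\ H\ }\pi_n^s(D_2A)\tag{2}$$

is exact [Mil74]. The James–Hopf invariant $H$ is additive and natural for maps of spaces. Its composite with the transfer $D_2A\to A\wedge A$ is the reduced diagonal $\Delta$ [Kuh01].

**Proposition 5.3.** *The tangential covering can be chosen so that $\alpha$ comes from $\pi_n(A)$.*

*Proof when $n=5$.* By Freudenthal's theorem, we only need the image of $\alpha$ in $\pi_4^s(\mathbb P)=\mathbb Z/2$ to vanish. We change this image by a modification inside a ball.

Add a trivial $S^3$ of index 2, and twist $\theta$ over it by three times a generator of $\pi_3SO$. The obstruction to extending the twisted trivialization over the ball, rel boundary, is dual to three times the meridian. Cancel it by inserting $S^1\times\Sigma_2$ along the meridian.

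The sphere contributes the nonzero element of $\pi_4^s(\mathbb P)$. The component $S^1\times\Sigma_2$ has a product framing, so it contributes a multiple of $\eta$, which is zero. ∎

*Proof when $n=6$.* Since $\pi_5^s(\mathbb P)=0$, we have $\pi_6^s(T)=\pi_6^s(A)$. The group $\pi_6^s(D_2A)$ is the symmetric square of $V$. The transfer of $H(\alpha)$ in $V\otimes V$ vanishes, because $U^2=0$. So $H(\alpha)=a^2$ for some $a\in V$. Also $H(a\nu_{\mathbb H})=a^2$, by (2) for $S^3$, since $\nu_{\mathbb H}$ does not desuspend to $S^3$.

Represent $a$ by a loop in $X$, and insert the product of this loop with the 5-dimensional modification above. By the case $n=5$, with a point in place of $M$, the class of that modification is $\nu_{\mathbb H}$ on the bottom cell plus an unstable class. The product of the unstable class with the loop is again unstable, because $S^5\wedge S^1_+\simeq S^5\vee S^6$. So $\alpha$ changes by $a\nu_{\mathbb H}$ plus an unstable class, and now $H(\alpha)=0$. ∎

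*Proof when $n=7$.* No modification is needed. The transfer $\pi_6^s(\mathbb P)\to\pi_6^s=\mathbb Z/2$ is an isomorphism, by the Kahn–Priddy theorem [KP72]. It sends the image of $\alpha$ to the framed manifold $S(\nu)$. Inside $X$, this manifold is framed bordant to $F\times S^3$, with the framing of $S^3$ twisted by a multiple of 8. So it bounds, and $\alpha\in\pi_7^s(A)$. We show that $H(\alpha)=0$ in three steps.

Let $V_0$ be the kernel of $\eta:V\to\pi_4(A)/2$. Since the first $k$-invariant of $A$ is $\eta\circ Sq^2$ mod 2, the annihilator of $V_0$ is the kernel of $Sq^2$ on $H^3(A;\mathbb Z/2)$. By the Künneth theorem in stable homotopy, $\pi_7^s(A\wedge A)$ contains

$$\big((V\otimes\pi_4A)\oplus(\pi_4A\otimes V)\big)\big/\big(a\otimes a'\eta-a\eta\otimes a'\big).\tag{3}$$

In particular, $\eta$ kills the subgroup $V_0\otimes V+V\otimes V_0$ of $\pi_6^s(A\wedge A)$.

*Step 1: $\Delta\alpha=0$.* The group $H_7(A\wedge A;\mathbb Z)$ has exponent 2, and $U^2=0$. So $\Delta\alpha$ has zero Hurewicz image, and $\Delta\alpha=\eta v$ for some $v\in V\otimes V$. It suffices to show that $\langle z\otimes z',v\rangle=0$ whenever $z=Ux$ and $z'=Uy$ are killed by $Sq^2$. This condition says that $w_1x^2=w_1y^2=0$ in $Y$.

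The number $\langle z\otimes z',v\rangle$ is the value of

$$Sq^2(z\otimes z')+Sq^1(z\otimes Sq^1z')\tag{4}$$

on the top cell of the mapping cone of $\Delta\alpha$. We compute it in $T\wedge T$.

Let $\psi:T_\nu\to T$ be the squaring map from the Thom space of $\nu$, with cofiber $C_\psi$. Then $\Delta\alpha=(1\wedge\psi)\beta$, where $\beta\in\pi_7^s(T\wedge T_\nu)$ is represented by the zero set of a section of $\nu$ over $R_2$. So the mapping cone maps stably to $T\wedge C_\psi$.

The space $C_\psi$ is the suspension of the Thom space of the tautological line bundle over $S(\zeta)$. Let $\hat U$ be the suspended Thom class. It extends $U$ and satisfies

$$Sq^1\hat U=w_1\hat U+U',\qquad Sq^2\hat U=0,$$

where $U'$ is the coboundary of the Thom class of $\nu$. With $\hat Uy$ in place of $z'$, the Cartan formula turns (4) into $z\otimes Sq^2(\hat Uy)=Ux\otimes U'y^2$. Thus

$$\langle z\otimes z',v\rangle=\langle w_2\,xy^2,[R_2]\rangle.$$

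Put $c=w_2+w_2(M)$. The kernel of $H^3(BO(2)\times M)\to H^3(Y)$ is spanned by $c\,H^1$ and $Sq^1c=w_1w_2+w_3(M)$. Comparing coefficients of $w_2$ shows that $w_1y^2$ lies in this kernel only if $y^2$ is $0$ or $w_2(M)$. In both cases $w_2\,xy^2=xy^4=Sq^2(xy^2)$ on $R_2$. This vanishes because $v_2(R_2)=w_2(\zeta)=0$.

*Step 2: for each $x:M\to\mathbb P$, the image $\alpha_x\in\pi_7^s(T_0\wedge\mathbb P)$ of $\alpha$ is unstable.* Its component in $A_0\wedge\mathbb P$ is unstable by Freudenthal's theorem. Let $\alpha'\in\pi_6^s(\mathbb P\wedge\mathbb P)$ be the other component. Since $u^3=(w_1^2+w_2)u+w_1w_2$, Lemma 3.2 gives

$$\langle u^3\otimes u^3,\alpha'\rangle=\langle(w_1^2+w_2)x^3,[R_2]\rangle=\langle v_4(M)x^3,[M]\rangle=0.$$

Consider the Atiyah–Hirzebruch spectral sequence $\tilde H_p(\mathbb P;\pi_q^s\mathbb P)$ in total degree 6. The terms $(5,1)$ and $(4,2)$ support injective differentials $d_2$, because $Sq^2u^3=u^5$ and $Sq^2u^2=u^4$. The term $(3,3)$ is $\mathbb Z/2$, detected by $u^3\otimes u^3$. The term $(1,5)$ is zero. So $\alpha'$ lies in the term $(2,4)$.

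That term is generated by $\rho\,\nu_{\mathbb H}$, where $\rho\in\pi_3^s(\mathbb P\wedge\mathbb RP^2)$ projects to the bottom cell of $\mathbb P\wedge S^2$. After one suspension this is a composite $S^7\to S^4\to\Sigma\mathbb P\wedge\mathbb P$ of maps of spaces.

*Step 3: $H(\alpha)=0$.* Map $A$ stably to $\Sigma^3HV$, which is a wedge of copies of $\Sigma^3H\mathbb Z/2$ indexed by a basis of classes $Ux$. The extended square of this wedge splits into extended squares and cross terms. The cross terms of $H(\alpha)$ are determined by its transfer, so they vanish by Step 1. The other terms are images of the classes $H(\alpha_x)$, so they vanish by Step 2.

The spectrum $\Sigma^3HV$ is built from $A$ with cells of dimension at least 5. Hence $H(\alpha)$ is the image of some $\chi\in V\otimes\pi_4A$ under $A\wedge A\to D_2A$. Its transfer is the sum of $\chi$ and its transpose, and this is zero. By (3), we have $\chi=(1\otimes\eta)v'$ for some $v'\in V\otimes V$ whose image in $(V/V_0)^{\otimes2}$ is symmetric.

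Modulo $V_0\otimes V+V\otimes V_0$, the element $v'$ is thus a sum of terms $a\otimes a'+a'\otimes a$ and $a\otimes a$. Terms of the first kind vanish in $D_2A$. For the second kind, $\eta\,a^2=0$ already in $D_2S^3=\Sigma^3(\mathbb P/\mathbb RP^2)$, since $Sq^2u^3=u^5$. So $H(\alpha)=0$, and (2) finishes the proof. ∎

### 5.3. Returning to the original manifold

**Move 5.4** (Follow an ambient surgery). Suppose a good covering is given, and perform an ambient surgery on $R_2$ in $M$, along an arc or a 2-disk away from $F\times D^4$. Its trace lies in $M\times I$, and $\theta$ extends over $M\times I$. This gives a new tangential covering. It also gives a framed handle attached to $D(\zeta)$, with a double covering over the handle's circle bundle.

Attach this handle to $S^n\times I$. The framing extends, and so does the double covering of the exterior $E$. We now cancel the handle in the exterior.

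- For a 1-handle, close up the pushed-off core by any arc in $E$. Add a meridian if necessary, so that the resulting circle lifts to the double covering. Surger this circle, with the framing that extends the stable framing.
- For a 2-handle, assume that $\pi_1E=\mathbb Z/2$. The pushed-off attaching circle lifts to the double covering, so it bounds an embedded disk in $E$. This disk and the pushed-off core form a 2-sphere. Its normal bundle is trivial because the ambient manifold is stably framed. Surger this sphere.

In both cases we return to $S^n$, with its standard framing and with a double covering of the exterior. So the new covering is good.

The arc in the first case is arbitrary. Using 1-handles, we can therefore make $R_2$ connected and nonorientable, and make a generating set of meridians of $\pi_1E$ commute. Then $\pi_1E=\mathbb Z/2$, and further moves preserve this.

**Proposition 5.5.** *Suppose that $M_1$ is connected and has a good covering. Let $M_2$ be obtained from $M_1$ by an oriented surgery on a sphere $S$ of dimension $j\le\min(3,n-3)$. Then $M_2$ has a good covering.*

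*Proof.* By general position, $S$ misses $F\times D^4$. Arrange that $\pi_1E=\mathbb Z/2$. We must move $R_2$ off $S$, and then extend $\theta$ across the surgery. The obstruction to the extension lies in $\pi_jSO$.

For $j=0$ there is nothing to do. For $j=1$, the framing $\theta$ does not extend over a meridian disk of $R_2$, because the derivative of $z^2$ winds once. So pushing $S$ through $R_2$ changes the obstruction, and we can make it vanish.

For $j=2$, the sphere meets $R_2$ in an even number of points, since $R_2$ is dual to $w_2(M_1)$. Remove them by Move 5.4 along arcs in $S$. There is no obstruction, as $\pi_2SO=0$.

For $j=3$, the intersection $S\cap R_2$ is a link, which we may take to be nonempty. A connected spanning surface in $S$ is built from its boundary with 1-handles and a 2-handle. Move 5.4 along these handles removes the intersection.

If we first perform an extra move along a small half-twisted band, the normal Euler number of this nullbordism in $S\times I$ changes by $\pm2$. By Lemma 3.2, the obstruction in $\pi_3SO=\mathbb Z$ then changes by $\pm3$. So we can make the obstruction a multiple of 8. After the surgery, cancel it by inserting copies of $S^{n-4}\times\Sigma_3$ parallel to the belt sphere. ∎

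*Proof of Theorem 1.3.* Choose a tangential covering by Propositions 5.2 and 5.3. There is a connected bordism $\hat R$ over $Y$, with $T\hat R\oplus\zeta$ framed, from $R_2$ to a manifold embedded as in Definition 5.1. Attach the disk bundle $D(\nu)$ over $\hat R$ to $M\times I$, along the tubular neighborhood of $R_2$. This gives a bordism $W$ from $M$ to a connected manifold $M_1$ with a good covering.

The map to $Y$ provides a retraction $r:W\to M$ and a spin structure on $TW-r^*TM$. We can therefore kill the kernel of $r$ on $\pi_1$ and $\pi_2$ by surgery in the interior of $W$. When $n=7$ we also kill its kernel on $\pi_3$. Then $(W,M)$ is 2-connected, and it is 3-connected when $n=7$.

An $i$-connected cobordism of dimension at least $i+4$ has a handle decomposition with no handles of index at most $i$ [Wal71]. Turning such a decomposition of $W$ upside down, we obtain $M$ from $M_1$ by surgeries on spheres of dimension at most $\min(3,n-3)$. By Proposition 5.5, $M$ has a good covering. When $n=5$, no component of index 3 has been introduced. Lemma 3.4 and Theorem 1.4 complete the proof. ∎

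## 6. Examples

The following examples use the known obstructions of [BE78, Bra79], in the form of Lemma 3.2. A factor $S^0$ should be omitted.

**Example 6.1.** The bound $n\le7$ is necessary. By Lemma 3.2, every smooth branched covering of a sphere satisfies $w_4^2=w_2w_6$. For $n\ge8$, the manifold $\mathbb HP^2\times S^{n-8}$ has $w_2=0$ and $w_4^2\ne0$.

**Example 6.2.** Simple coverings do not suffice when $n\ge6$. The class $p_1(\mathbb CP^3\times S^{n-6})$ is four times a generator, so it is nonzero mod 3.

**Example 6.3.** The branch set cannot always be orientable. The 5-manifold $SU(3)/SO(3)$ has $w_3\ne0$, so $w_1(\nu)\neq0$ for every smooth branched covering of $S^5$ by it.

## 7. Further questions

The degree of our coverings depends on $M$, while Theorem 2.1 uses five sheets for every 4-manifold.

**Question 7.1.** Can the degree in Theorem 1.3 be bounded in terms of $n$ alone?

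**Question 7.2.** If $n=6$ or $7$ and $p_1(M)\equiv0\pmod3$, is $M$ a simple smooth branched covering of $S^n$?
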